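\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Psix}{\mathrm{P}_{\mathrm{VI}}}
\newcommand{\dlog}{\mathrm{d}\log}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Supp}{Supp}

\title[Asymptotics of the $q$-Painlev\'e equations]{On the asymptotics of the $q$-Painlev\'e equations and their connection problem}
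\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the behaviour at $t=0$ and $t=\infty$ of the general solution of every $q$-Painlev\'e equation in Sakai's classification, for every direction of translation. We assume that $0<|q|<1$ and that the initial value space contains no complete curve. The solutions form a del Pezzo surface minus an elliptic curve, and the translation defines a divisor class on this surface. Its Zariski decomposition decides between two behaviours. Either the solutions are convergent power series, whose limits fill out a more degenerate initial value space, or they behave like complex powers of $t$, with exponent given by a conic bundle. This describes all solutions outside at most eight disjoint lines, and the mapping from a solution to its asymptotic data is the contraction of these lines. The nonlinear connection problem is therefore solved by a birational transformation between two del Pezzo surfaces.
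\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A principal use of a monodromy manifold is to relate the behaviours of one Painlev\'e transcendent at different critical points. Jimbo \cite{Jimbo} did this for the sixth Painlev\'e equation. Among the $q$-difference Painlev\'e equations, a comparable theory is, to our knowledge, available only for $q\Psix$. In this paper, we describe the general solution of an arbitrary $q$-Painlev\'e equation at both critical points and determine how the two descriptions are related.

Fix $q\in\C$ with $0<|q|<1$. By a \emph{Sakai pair} we mean a smooth projective rational surface $Y$ with a reduced divisor $D\in|-K_Y|$ of the following kind. It is a cycle of $d$ rational curves $D_i$ (a nodal curve if $d=1$), we have $D\cdot D_i=0$ for all $i$, and $\mathcal O(D)|_D$ corresponds to $q$ under one of the two natural isomorphisms $\Pic^0(D)\cong\C^*$. These are the surfaces of multiplicative type $A_{d-1}^{(1)}$ in \cite{Sakai}, with $1\le d\le 9$. The values $d=1,2,3$ give the symmetry types $E_8^{(1)},E_7^{(1)},E_6^{(1)}$, and $q\Psix$ has $d=4$. The \emph{initial value space} is $U=Y\setminus D$.

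Let $Q\subset\Pic(Y)$ be the orthogonal complement of the $D_i$ and let $\delta=[D]$. The lattice $Q/\Z\delta$ is negative definite. Restriction to $D$ gives the \emph{parameters} of the pair,
\[
\chi:Q\to\C^*,\qquad \chi(\delta)=q.
\]

A \emph{$q$-Painlev\'e equation} consists of an algebraic family of Sakai pairs $(Y_t,D_t)$, with no monodromy on $\Pic(Y_t)$, and an algebraic family of isomorphisms
\begin{equation}\label{eq:T}
T:(Y_t,D_t)\to(Y_{pt},D_{pt}),\qquad 0<|p|<1,
\end{equation}
whose action on $Q$ has infinite order. Both families are defined for all but finitely many $t\in\C^*$. Some power of $T$ fixes each $D_i$ and acts trivially on $Q/\Z\delta$. Replacing $T$ by this power, we have
\begin{equation}\label{eq:alpha}
T_*\beta=\beta+(\alpha\cdot\beta)\,\delta\qquad(\beta\in Q)
\end{equation}
for a nonzero \emph{translation vector} $\alpha\in(Q/\Z\delta)\otimes\Q$. Thus every translation in each of Sakai's multiplicative symmetry groups is included. We fix a spiral $t_n=p^nt_0$ on which \eqref{eq:T} is defined. A \emph{solution} is a sequence $u_n\in U_{t_n}$, $n\in\Z$, with $u_{n+1}=T(u_n)$.

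For $q\Psix$, Mano \cite{Mano} constructed two-parameter families of solutions at each critical point and computed their monodromy, and Jimbo et al.\ \cite{JNS} gave series expansions of the general solution. Following Ohyama et al.\ \cite{ORS}, Joshi and Roffelsen \cite{JR} identified the solution space with an affine Segre surface. Roffelsen \cite{Rof} then solved the connection problem explicitly on this surface, and showed that its sixteen lines correspond to truncated expansions.

For the other equations, the results known to us construct families of solutions near one critical point at a time. They include convergent expansions for an equation of type $E_7^{(1)}$ \cite{JRA1}, series for $q\mathrm P_{\mathrm V}$ and $q\mathrm P_{\mathrm{III}}$ \cite{MN}, and the unstable quicksilver solutions of $q\mathrm P_{\mathrm I}$ and $q\mathrm P_{\mathrm{II}}$ \cite{Joshi,Holroyd}. Such constructions leave two global questions. Which initial values lead to a given behaviour? How does the same solution behave at the other critical point? We address both, by a method that needs no Lax pair.

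\subsection{Main results}
Throughout, we assume the \emph{non-splitting conditions}
\begin{equation}\label{eq:ns}
\chi_{t_0}(\beta)\notin q^{\Z}\qquad(\beta\in Q,\ \beta^2=-2).
\end{equation}
They take the place of the non-resonance and non-splitting conditions of \cite{JR}. A complete curve in $U$ is a $(-2)$-curve on whose class $\chi=1$, so \eqref{eq:ns} excludes such curves.

Our main results are Theorems \ref{thm:I}, \ref{thm:II} and \ref{thm:conn}. They are stated on a del Pezzo surface $S$ of degree $d$ which compactifies the solution space. Theorem \ref{thm:I} treats the case in which $\alpha$ is, modulo $K_S$, a positive combination of disjoint lines. A solution then converges as $t\to0$, in normalised coordinates, exactly when it avoids these lines. Theorem \ref{thm:II} treats the only other case, in which $\alpha$ singles out a conic bundle on $S$ and the solutions behave like complex powers of $t$. In both cases the asymptotic data are given by a birational morphism on $S$. Theorem \ref{thm:conn} is the resulting solution of the connection problem.

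The surface $S$ is constructed in Proposition \ref{prop:S}, which we need as a tool. That del Pezzo surfaces should appear was conjectured by Chekhov et al.\ \cite{CMR} and by Ramis and Sauloy \cite{RS}; see also \cite{RoSt}. Our construction adapts the $L^2$ method of compactification used by Hein et al.\ \cite{HSVZ}. The degeneration behind Theorem \ref{thm:II} is known for elliptic surfaces as the Sen limit, and we resolve it as Clingher et al.\ do in \cite{CDW}. Our local linearisations are of the classical Poincar\'e--Koenigs kind. The main work lies in showing that they capture all solutions outside finitely many lines.

\subsection{Notation}
We freely replace $T$ by a power and $t$ by a root of $t$. This multiplies $\alpha$ by a positive integer, and the omitted terms of a solution are recovered by a bounded number of steps of the original equation.

We write $\omega$ for the $2$-form with polar divisor $D$ such that
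\begin{equation}\label{eq:period}
\chi(\beta)=\exp\Big(\frac1{2\pi i}\int_\beta\omega\Big)
\end{equation}
for all $2$-cycles $\beta$ in $U$; see \cite{Looijenga,Sakai}. Its double residues at the nodes of $D$ are $\pm1$, and $T^*\omega=\omega$. Since $\chi_{pt}(T_*\beta)=\chi_t(\beta)$, equation \eqref{eq:alpha} shows that the rational function $\chi_t(\beta)$ is a monomial in $t$.

If $\sigma$ is a defining section of $D$, measured in a smooth metric with $|\sigma|\le1$, we put $h=-\log|\sigma|$. A \emph{line} on a del Pezzo surface is a $(-1)$-curve. In estimates, $C$ and $c$ are positive constants which may change from one occurrence to the next.

\subsection{Outline of the paper}
Section \ref{sec:results} contains the precise statements. The surface $S$ is constructed in Section \ref{sec:S}. In Section \ref{sec:deg}, we extend the equation across $t=0$. Theorem \ref{thm:I} is proved in Section \ref{sec:I}, and Theorems \ref{thm:II} and \ref{thm:conn} in Section \ref{sec:II}. Section \ref{sec:conc} records what is left open.

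\section{Detailed Statement of Results}\label{sec:results}

We state the asymptotic results at $t=0$, and may assume that $t_0$ is small. The results at $t=\infty$ follow by replacing $(T,t,\alpha)$ with $(T^{-1},1/t,-\alpha)$.

\subsection{The surface of solutions}

\begin{proposition}\label{prop:S}
For any Sakai pair $(Y,D)$, there are a smooth projective surface $S$, a smooth anticanonical curve $E\cong\C^*/q^\Z$ with $E^2=d$, and a biholomorphism $U\cong S\setminus E$, with the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item The form $\omega$ has a simple pole along $E$, and $\rho=-\log\dist(\cdot,E)$ satisfies
\begin{equation}\label{eq:rho}
\rho=\frac{d\,h^2}{2\,|\log|q||}+O(h)\qquad(h\to\infty).
\end{equation}
\item The biholomorphism induces an isometry $Q/\Z\delta\cong K_S^\perp$, under which $\chi\bmod q^\Z$ becomes the restriction map $K_S^\perp\to\Pic^0(E)\cong\C^*/q^\Z$.
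\item For a family $(Y_t,D_t)$ with $d$ constant, the pairs $(S_t,E_t)$ and the biholomorphisms can be chosen, locally in $t$, to form a holomorphic family.
\end{enumerate}
\end{proposition}

If $U$ contains no complete curve, then $E$ is ample and $S$ is a del Pezzo surface. From now on $S=S_{t_0}$, and we identify a solution with its initial value $u_0\in S\setminus E$. By (ii), we may regard $\alpha$ as a rational divisor class on $S$. We shall find that
\begin{equation}\label{eq:zariski}
\alpha\equiv m_0f+m_1L_1+\dots+m_lL_l\pmod{\Q K_S},
\end{equation}
where the $L_i$ are disjoint lines and $m_1,\dots,m_l>0$. Here either $m_0=0$, or $m_0>0$ and $f$ is the fibre class of a conic bundle with $f\cdot L_i=0$.

The right-hand side of \eqref{eq:zariski} is effective and not big. It is therefore the point at which $\alpha+\Q K_S$ enters the effective cone, written in its Zariski decomposition. In particular, \eqref{eq:zariski} is unique and can be found by a calculation in $\Pic(S)$.

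\subsection{Normalised coordinates}
Consider surfaces
\begin{equation}\label{eq:W}
y^2=x^3+b_2x^2+b_4x+b_6,\qquad (b_2,b_4,b_6)|_{w=0}=(z^2,0,0),
\end{equation}
in $\PP(1,1,2,3)$ with coordinates $(z,w,x,y)$. Here $b_j$ is a form of degree $j$ in $(z,w)$, with coefficients rational in $t$ and regular at $t=0$. Let $P$ be the point of the nodal cubic $\{w=0\}$ at which $(y+zx)/(y-zx)=q$.

\begin{lemma}\label{lem:normal}
There is an equation \eqref{eq:W} such that, for small $t\ne0$, the space $U_t$ is obtained by blowing up $P$ and removing the strict transform of $\{w=0\}$. It can be chosen to be of one of the following two types.
\begin{enumerate}[label={\rm(\Roman*)}]
\item At $t=0$, the surface \eqref{eq:W} has at most du Val singularities.
\item We have $b_4=t^\nu a_4$ and $b_6=t^{2\nu}a_6$, with $\nu\ge1$ and $a_4,a_6$ regular at $t=0$. At $t=0$, we have $b_2=z^2-4w^2$ and $a_4^2-4b_2a_6\not\equiv0$.
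\end{enumerate}
\end{lemma}

Let $\cY$ be the threefold \eqref{eq:W}, over a neighbourhood of $t=0$, blown up along the section $P$. In type I put $\cX=\cY$. In type II, let $\cX$ be the blow-up of $\cY$ in the ideal $(x,y,t^\nu)$. We write $\cD$ for the strict transform of $\{w=0\}$, $\cX_0$ for the fibre at $t=0$, and $\cU=\cX\setminus\cD$. The function $h$ is now defined on $\cU$, using $\cD$.

\subsection{Asymptotics of type I}
In type I, the fibre $U_+$ of $\cU$ at $t=0$ is the initial value space of a Sakai pair with the same $q$, and contains no complete curve (Lemma \ref{lem:smooth}). Write $U_+=S_+\setminus E_+$, as in Proposition \ref{prop:S}.

\begin{theorem}\label{thm:I}
In type I, equation \eqref{eq:zariski} holds with $m_0=0$, and $S_+$ has degree $d+l$. After replacing $T$ by a power, the following statements hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item A solution converges to a point of $U_+$ as $n\to+\infty$ if and only if $u_0\notin L_1\cup\dots\cup L_l$. In that case $u_n=u(t_n)$ for large $n$, where $u(t)$ is a section of $\cU$ holomorphic at $t=0$.
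\item Every point of $U_+$ is the limit of exactly one solution. The mapping $u_0\mapsto\lim u_n$ extends to a morphism $\pi_+:S\to S_+$, which is the contraction of $L_1,\dots,L_l$.
\item If $u_0\in L_i$, then $cn\le h(u_n)\le Cn$ for all large $n$.
\end{enumerate}
\end{theorem}

\subsection{Asymptotics of type II}\label{subsec:II}
Over $\{w=1\}$, the threefold $\cX$ is covered by the charts
\begin{align}
&\eta^2=x+b_2+a_4\zeta+a_6\zeta^2,\quad x\zeta=t^\nu, &&\eta=y/x,\label{eq:neck}\\
&y_1^2=t^\nu x_1^3+b_2x_1^2+a_4x_1+a_6, &&(x_1,y_1)=(x,y)/t^\nu.\label{eq:right}
\end{align}
Put $s_\pm=(z\pm\eta)/2$. The fibre $\cX_0$ has two components.

The component $F_L$, on which $\zeta=0$, is the projective $(s_+,s_-)$-plane blown up at $P$. It is ruled by $z_L=s_++qs_-$, with fibre coordinate $s_+$. The component $F_R$, on which $x=0$, is the conic bundle over the $z$-line given by \eqref{eq:right} at $t=0$. On each component, $\cD$ cuts out the fibre at infinity.

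The components meet along the conic $\Sigma=\{s_+s_-=1\}$, with coordinate $s=s_+$. On $\Sigma$ we have
\begin{equation}\label{eq:rulings}
z_L=s+q/s,\qquad z=s+1/s.
\end{equation}
The two rulings thus induce the involutions $s\mapsto q/s$ and $s\mapsto1/s$ of $\Sigma$. Using \eqref{eq:rulings} to parametrise their bases by $s$, we define fibre coordinates
\begin{equation}\label{eq:r}
r_L=\frac4q\Big(s-\frac qs\Big)^2\frac{s_+-s}{s_+-q/s},\qquad
r_R=\frac{b_2x_1+\frac12a_4+(s-1/s)\,y_1}{2b_2}.
\end{equation}
They are normalised by $r_L/x\to1$ and $r_R/x_1\to1$ at the point $s\in\Sigma$.

We show in Proposition \ref{prop:extend} that a power of $T$ extends to $\cU$. We denote its restriction to $t=0$ by $M$. There is an integer $k>0$ with $p^\nu=q^k$ such that
\begin{equation}\label{eq:M}
M:\quad s\mapsto s,\quad r_L\mapsto g(s)\,r_L,\quad r_R\mapsto s^{-2k}r_R,\qquad g(s)=(q/s^2)^k.
\end{equation}

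We now build the space of asymptotic data. Let
\[
\cA=\{|q|^{1/2}<|s|<1\},\qquad I_L=q^{1/2}[-2,2],\qquad I_R=[-2,2].
\]
By \eqref{eq:rulings}, $\cA\cup I_L$ is an open disc in the $z_L$-plane and $\cA\cup I_R$ is an open disc in the $z$-plane. Restrict $F_L$ and $F_R$ to these discs. In each singular fibre of $F_R$ over $\cA$, contract the component on which $r_R\equiv0$. Over $\cA$, both surfaces are now $\cA\times\PP^1$, and we glue them by
\begin{equation}\label{eq:glue}
r:=r_L=t^\nu r_R.
\end{equation}
The result is a smooth conic bundle $\overline V_t$ over $\PP^1$, hence a rational surface. The two pieces of $\Sigma$ glue to a curve $E_+\cong\C^*/q^\Z$. Put
\[
V_t=\overline V_t\setminus E_+,\qquad S_+=\overline V_{t_0}.
\]

For $F=F_L$ or $F_R$, let $F^\circ=F\setminus(\Sigma\cup\cD)$. We fix a holomorphic trivialisation $(v,t)\mapsto\iota_t(v)$ of $\cU$ near $F^\circ$, given in Section \ref{subsec:wave}.

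\begin{definition}\label{def:datum}
A solution has asymptotic datum $v\in V_{t_0}$ in either of the following cases, where $n\to+\infty$.
\begin{enumerate}[label={\rm(\alph*)}]
\item We have $v=(s,r)\in\cA\times\C^*$, $u_n\to s\in\Sigma$ and $x(u_n)/g(s)^n\to r$.
\item The point $v$ lies over $I_L$ or $I_R$, and $M^{-n}\iota_{t_n}^{-1}(u_n)\to v$.
\end{enumerate}
\end{definition}

With $s=q^\theta$, case (a) reads $x\sim r\,(t/t_0)^{\nu(1-2\theta)}$. Case (b) consists of the oscillatory behaviours and, at the ends of the segments, the logarithmic ones.

\begin{theorem}\label{thm:II}
In type II, equation \eqref{eq:zariski} holds with $m_0>0$. There is a morphism $\pi_+:S\to S_+$, the contraction of at most $8-d$ disjoint lines, with the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item A solution has an asymptotic datum if and only if $u_0$ lies on none of the contracted lines. The datum is then $\pi_+(u_0)$. Every point of $V_{t_0}$ is the datum of exactly one solution.
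\item The conic bundle $S\to S_+\to\PP^1$ has the fibre class $f$ of \eqref{eq:zariski}.
\item In case {\rm(a)}, $s_+(u_n)$ and $x(u_n)/(rg(s)^n)$ are, for large $n$, convergent power series in
\[
t_n,\qquad r\,g(s)^n,\qquad t_n^\nu\,r^{-1}g(s)^{-n},
\]
with coefficients holomorphic in $s$ and constant terms $s$ and $1$. In case {\rm(b)}, the convergence is geometric.
\end{enumerate}
\end{theorem}

\subsection{The connection problem}
Let $\pi_-:S\to S_-$ and $E_-$ be the corresponding objects at $t=\infty$.

\begin{theorem}\label{thm:conn}
For any $q$-Painlev\'e equation satisfying \eqref{eq:ns}, the types at $t=0$ and $t=\infty$ are determined by the decompositions \eqref{eq:zariski} of $\alpha$ and $-\alpha$. Every solution outside finitely many lines has asymptotic data at both critical points, and these are related by the birational map of del Pezzo surfaces
\[
\pi_-\circ\pi_+^{-1}:S_+\dashrightarrow S_-.
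\]
This map preserves the $2$-forms and sends $E_+$ isomorphically to $E_-$. Given the pairs $(S_\pm,E_\pm)$, it is determined by $\chi_{t_0}\bmod q^\Z$ up to finitely many possibilities.
\end{theorem}

\begin{remark}
The table gives some examples. In it, $K=K_S$, and $\alpha$ is specified modulo $K$ and up to a positive multiple.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|l|l|l}
$d$&$\alpha$&$t\to0$&$t\to\infty$\\\hline
$1$&a root of $E_8$&I, the line $\alpha-K$&I, the line $-\alpha-K$\\
$2$&a root of $E_7$&II, $f=\alpha-K$&II, $f=-\alpha-K$\\
$3$&a root of $E_6$&I, half of a double-six&I, the other half\\
$3$&a line $L$&I, the line $L$&II, $f=-K-L$\\
$4$&a conic $f_0$ ($q\Psix$)&II, $f=f_0$&II, $f=-K-f_0$\\
$8$&the line of $\mathbb F_1$&I, this line&II, the ruling
\end{tabular}
\end{center}
In the first row, the general solution is a convergent power series at both critical points, with limits in initial value spaces of symmetry type $E_7^{(1)}$. The two lines have intersection number $3$, so at most three solutions fail to converge at both points. In the third row, $S_\pm=\PP^2$ and the connection map is a Cremona transformation of degree five.

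If both ends have type II, with fibre classes $f_\pm$, then for fixed general $s$ the base coordinate at $t=\infty$ is a rational function of $r$ of degree $f_+\cdot f_-$. This degree is $2$ for $q\Psix$ and $4$ in the second row.
\end{remark}

\section{The Surface of Solutions}\label{sec:S}

In this section we prove Proposition \ref{prop:S}. We work with a family over a small disc $|t-t_*|<\epsilon$, so that part (iii) is proved at the same time.

\subsection{A model near the boundary}
Take the infinite cyclic cover of a small neighbourhood of $D$. The preimage $\widetilde D$ of $D$ is a chain of $(-2)$-curves $D_j$, $j\in\Z$, and a generator $\phi$ of the deck group sends $D_j$ to $D_{j+d}$.

The line bundles of $\sum D_j$ and $\sum jD_j$ have degree zero on every $D_j$, so they are trivial on $\widetilde D$. Extend trivialisations of them locally. This gives, near each point of $\widetilde D$, meromorphic functions $\lambda$ and $\mu$ with these two divisors, well defined up to holomorphic factors equal to $1$ on $\widetilde D$. Up to such factors, $\phi^*\lambda=q^{\pm1}\lambda$, and $\phi^*\mu$ is a constant multiple of $\mu\lambda^d$. Reversing the chain if necessary and rescaling $\lambda$, we obtain
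\begin{equation}\label{eq:deck}
\phi^*(\mu,\lambda)=(\mu\lambda^d,q\lambda).
\end{equation}
Average the logarithms of the local functions with a $\phi$-invariant partition of unity. The resulting smooth functions $\mu,\lambda$ satisfy \eqref{eq:deck} exactly. Moreover, $\bar\partial\log\mu$ and $\bar\partial\log\lambda$ are $O(e^{-h})$, as are all their derivatives along logarithmic vector fields, uniformly on a fundamental domain. Also $\omega=\pm\dlog\mu\wedge\dlog\lambda+O(e^{-h})$.

The pair $(\mu,\lambda)$ extends to a smooth equivariant map into the toric surface with rays $(j,1)$, $j\in\Z$. Near $D_{j-1}\cap D_j$, the toric coordinates $\lambda^j/\mu$ and $\mu/\lambda^{j-1}$ are local equations of the two branches, multiplied by nonvanishing smooth functions. The map is therefore an isomorphism on $\widetilde D$ and a local diffeomorphism along it. Near the toric boundary, the quotient by \eqref{eq:deck} is a neighbourhood of the cycle in a parabolic Inoue surface. As $D$ is compact, we get a diffeomorphism between neighbourhoods of the two cycles.

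On the other hand, the quotient of $(\C^*)^2$ by \eqref{eq:deck} is a $\C^*$-bundle over $\C^*/q^\Z$. Complete it to a line bundle by adding the section $E=\{\mu=\infty\}$. The invariant function
\[
\rho=\log|\mu|+\frac{d\,(\log|\lambda|)^2}{2\,|\log|q||}+\frac d2\log|\lambda|
\]
is minus the logarithm of a Hermitian norm on this bundle. Its curvature shows that $E^2=d$. In the fundamental domain $d\log|\lambda|\le\log|\mu|\le0$ near $D$, we have $\log|\lambda|=-h+O(1)$. This gives \eqref{eq:rho}, and shows that the sets $\{\rho>R\}$ form a basis of punctured neighbourhoods of both $D$ and $E$. Thus $S=U\cup E$ is a compact topological manifold.

\subsection{Holomorphic charts along $E$}
\begin{proof}[Proof of Proposition \ref{prop:S}]
Near a point $\lambda_0\in E$, put $\xi=\log(\lambda/\lambda_0)$ and $v=\log|\mu|$. We use the flat metric in the coordinates $(\xi,\log\mu,t)$. A point of this region is moved into the fundamental domain by $O(\sqrt v)$ iterates of $\phi$, and the derivative of this iterate in logarithmic coordinates is $O(\sqrt v)$. Hence the true complex structure differs from that of the model by $O(e^{-c\sqrt v})$, with all derivatives. In what follows, we use the true complex structure.

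For large $R$, the function
\[
\psi=\epsilon^{-2}\big(|\xi|^2+|t-t_*|^2\big)+R/v
\]
has Levi form at least $cv^{-3}$ on $\{\psi<1\}$. This domain is Stein, since
\[
-\log(1-\psi)+v^2+|\xi|^2+|t|^2
\]
is a strictly plurisubharmonic exhaustion. The holomorphic form $\omega\wedge\mathrm dt$ is comparable to the flat volume form. We apply H\"ormander's estimate for $(3,1)$-forms \cite[Theorem VIII.6.1]{Demailly}, with weight $\psi$ and metric $i\partial\bar\partial\psi$. It gives solutions of $\bar\partial e_1=\bar\partial\xi$ and $\bar\partial e_2=\bar\partial\log\mu$ with
\[
\int|e_j|^2\le C\int_R^\infty v^3e^{-c\sqrt v}\,\mathrm dv.
\]
By interior elliptic estimates, the $e_j$ and their first derivatives are small on
\[
\{|\xi|<\epsilon/2,\ |t-t_*|<\epsilon/2,\ v>4R\}
\]
and tend to zero as $v\to\infty$. The universal cover of this set is convex, so the holomorphic map $(\xi-e_1,\ \mu^{-1}\exp e_2,\ t)$ is injective on the set. It extends continuously to $E$ as $(\xi,0,t)$. By invariance of domain, the extension is a chart.

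The transition maps between such charts are continuous, and holomorphic off $E$, so they are holomorphic. Thus $S$ is a compact complex surface, $E\cong\C^*/q^\Z$ is a smooth curve on it, and $\omega$ has a simple pole along $E$ with residue $\pm\dlog\lambda$. Since $E^2=d>0$, the surface $S$ is projective and $-K_S=E$ is nef and big. This proves (i) and (iii).

By the exact sequences of the pairs $(Y,U)$ and $(S,U)$, the group $H_2(U,\Z)$ maps onto both $Q/\Z\delta$ and $K_S^\perp$, preserving intersection numbers. Both lattices are nondegenerate, so both are the quotient of $H_2(U,\Z)$ by its radical. Finally, take a divisor in $K_S^\perp$ whose restriction to $E$ is $\partial\gamma$, for a $1$-chain $\gamma$. Attaching a tube along $\gamma$ turns it into a cycle in $U$, with period $\pm2\pi i\int_\gamma\dlog\lambda$. Comparison with \eqref{eq:period} gives (ii).
\end{proof}

\subsection{Mappings of moderate growth}
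The next lemma turns a growth estimate into a complete description of the image.

\begin{lemma}\label{lem:alg}
Let $S$ be a del Pezzo surface and $S'$ a smooth projective surface. Let $\omega,\omega'$ be $2$-forms without zeros, whose polar divisors are smooth irreducible curves $E,E'$. Put $\rho=-\log\dist(\cdot,E)$ and $\rho'=-\log\dist(\cdot,E')$. Suppose that $W:S'\setminus E'\to S\setminus E$ is holomorphic and injective, with
\[
W^*\omega=\omega',\qquad\rho\circ W\le C\rho'+C.
\]
Then $W^{-1}$ extends to a morphism $\pi:S\to S'$, which is the contraction of disjoint lines to points of $E'$ and maps $E$ isomorphically to $E'$. The image of $W$ is the complement of $E$ and these lines.

Furthermore, the group $\operatorname{Aut}(S,E)$ is finite.
\end{lemma}

\begin{proof}
Regular functions on the affine surface $S\setminus E$ pull back to functions with poles of finite order along $E'$. So $W$ is algebraic and, being injective, birational. Since $E$ is smooth, $\omega$ has no pole along any exceptional curve over $S$. Hence $W$ does not contract $E'$, and so it contracts no curve at all. It follows that $\pi=W^{-1}$ is a morphism.

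The curves contracted by $\pi$ are lines, because $S$ is del Pezzo. They are disjoint, because their intersection matrix is negative definite. Comparing canonical divisors shows that $\pi^*E'$ is the sum of $E$ and these lines.

The group $\operatorname{Aut}(S,E)$ is linear algebraic. It preserves an ample line bundle on $E$, so it acts on $E$ through a finite group. The Lie algebra of the kernel lies in $H^0(T_S(-E))=H^0(\Omega_S^1)=0$.
\end{proof}

\section{The Degeneration at a Critical Point}\label{sec:deg}

\subsection{The normal form}
\begin{proof}[Proof of Lemma \ref{lem:normal}]
Consider the generic fibre $Y$ over $\C(t)$. As there is no monodromy, all divisor classes and all $(-1)$-curves are defined over $\C(t)$. By \eqref{eq:ns}, there are no $(-2)$-curves outside $D$.

Contract a $(-1)$-curve and pass to the anticanonical model. This is a del Pezzo surface of degree one with at most du Val singularities, hence a sextic $y^2=x^3+c_4x+c_6$ in $\PP(1,1,2,3)$. The image of $D$ is a nodal anticanonical curve, which we take to be $\{w=0\}$. The surface is smooth off this curve.

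The $(-1)$-curve maps to a smooth point $P$ of $\{w=0\}$. We have $\mathcal O(D)|_D=\mathcal O(P_0-P)$, where $P_0$ is the point $z=w=0$. Since $q\ne q^{-1}$, this distinguishes the two branches at the node, so they are defined over $\C(t)$. We can therefore scale $z$ so that $(c_4,c_6)=(-z^4/3,\,2z^6/27)$ at $w=0$. A shift of $x$ by $z^2/3$ turns this curve into $y^2=x^3+z^2x^2$. Its multiplicative coordinate $(y+zx)/(y-zx)$ equals $1$ at $P_0$. It equals $q$ at $P$, for a suitable sign of $y$.

Remove the term $z^3w$ from $c_4$ by a shift of $z$. Then multiply $w$ by a rational power of $t$, chosen so that all coefficients are regular at $t=0$ and some term involving $w$ is nonzero there. This is possible because the generic surface is not a cone. At $t=0$, there is now no linear form $\ell$ with $\ell^4\mid c_4$ and $\ell^6\mid c_6$. If the discriminant does not vanish identically at $t=0$, the limit is a minimal Weierstrass model, and we have type I.

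Otherwise $(c_4,c_6)=(-b^2/3,\,2b^3/27)$ at $t=0$, with $b=z^2+\gamma w^2$ and $\gamma\ne0$. Scaling $w$ and shifting $x$, we obtain \eqref{eq:W} with $(b_2,b_4,b_6)=(z^2-4w^2,0,0)$ at $t=0$. Let
\[
\nu=\min(\operatorname{ord}_tb_4,\tfrac12\operatorname{ord}_tb_6),
\]
and define $a_4,a_6$ accordingly. Suppose $a_4^2=4b_2a_6$ at $t=0$. As $b_2$ is squarefree, we have $a_4=2b_2a$ and $a_6=b_2a^2$ there, for a nonzero quadratic form $a$ divisible by $w$. In particular, $\nu$ is an integer, and the shift $x\mapsto x-t^\nu a$ increases it. This can happen only finitely often, because the discriminant is unchanged and has order at least $2\nu$. After a last passage to $t^{1/2}$, if needed, we have type II.
\end{proof}

The threefolds $\cY$ and $\cX$ are local complete intersections with normal general fibre and reduced central fibre, so they are normal. On $\{w=1\}$ we have
\begin{equation}\label{eq:omega}
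\pm\omega=\frac{\mathrm dz\wedge\mathrm dx}{y}=\frac{\mathrm dz\wedge\mathrm dx}{\eta x}=\frac{\mathrm dz\wedge\mathrm dx_1}{y_1},
\end{equation}
and $\omega$ generates the relative dualising sheaf of $\cU$. Write $\omega_0$ for its restriction to $t=0$, and $\Omega=\omega\wedge\dlog t$. Then $T^*\Omega=\Omega$.

\begin{lemma}\label{lem:smooth}
The components of $\cX_0$ are rational surfaces with at most du Val singularities, and they are smooth off $\cD$. In type I, $U_+$ is the initial value space of a Sakai pair with the same $q$, and contains no complete curve.
\end{lemma}

\begin{proof}
For the first assertion, only $F_R$ needs attention. It is smooth along $\Sigma$, by \eqref{eq:neck}. Elsewhere it is a double cover branched along the reduced curve $b_2x_1^2+a_4x_1+a_6=0$. A point of multiplicity greater than two on this curve lies over a simple zero $z_0$ of $b_2$. The equation is then $z-z_0$ times a quadratic polynomial in $x_1$ with invertible leading coefficient. So the point is triple, and its tangent cone is not a cube. All singularities are therefore of type $A$ or $D$.

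Suppose a component has a singular point off $\cD$. By simultaneous resolution after a base change \cite[\S4.3]{KM}, an exceptional $(-2)$-curve deforms to a cycle $\beta$ in $U_t$ with $\beta^2=-2$ and $\int_\beta\omega\to0$. The monomial $\chi_t(\beta)$ tends to $1$, so it is identically $1$. This contradicts \eqref{eq:ns}. The same argument excludes $(-2)$-curves in $U_+$.

In type I, the singularity at the node of $\{w=0\}$ is at worst of type $A$. So the preimage of this curve in the minimal resolution of $\cX_0$ is an anticanonical cycle, with normal bundle $\mathcal O(P_0-P)$ as before.
\end{proof}

In type II, solving \eqref{eq:neck} for $s_-$ identifies $\cU$ near $\Sigma$ with $\{x\zeta=t^\nu\}$, in the coordinates $(s_+,x,\zeta,t)$. Elsewhere $\cU$ is smooth. In particular, $\cU$ is $\Q$-factorial. We shall twice use the following consequence of $|q|\ne1$:
\begin{equation}\label{eq:dihedral}
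\parbox{0.8\textwidth}{a divisor on $\Sigma$ which is invariant under both $s\mapsto1/s$ and $s\mapsto q/s$ is supported on $\{0,\infty\}$.}
\end{equation}

\subsection{Invariance of the boundary}
The coordinates \eqref{eq:W} depend on a $(-1)$-curve, which $T$ does not preserve. The next lemma shows that $h$ is nevertheless almost invariant, uniformly as $t\to0$.

Choose a smooth threefold $\widetilde\cX$ with projective birational morphisms $\varphi_1,\varphi_2$ to $\cX$ such that $\varphi_2=T\circ\varphi_1$. Put $\cD_i=\varphi_i^*\cD$. We may assume that $\cD_1+\cD_2$, together with the central fibre $\widetilde\cX_0$, has simple normal crossing support.

\begin{lemma}\label{lem:invariance}
We have $\cD_1=\cD_2$. Consequently, $h\circ T-h$ is bounded for small $t\ne0$.
\end{lemma}

\begin{proof}
The difference $\cD_1-\cD_2$ is supported on $\widetilde\cX_0$. In the central fibre of $\cY$, the divisor $\cD$ cuts out an irreducible curve of self-intersection zero. Hence each $\cD_i$ is nef on $\widetilde\cX_0$, and has degree zero on every curve in $\widetilde\cX_0\cap\Supp\cD_i$.

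Let $m$ be the least rational number for which
\[
G=\cD_1-\cD_2+m\widetilde\cX_0
\]
is effective. By symmetry, it suffices to show that $m\le0$. Suppose that $m>0$.

Call a component of $\widetilde\cX_0$ \emph{free} if it is not contained in $\Supp G$. There is at least one. A free component lies in $\Supp\cD_2$, so on it $G$ is numerically equivalent to $\cD_1$. Since $-G$ is $\varphi_1$-nef, each fibre of $\varphi_1$ is either contained in $\Supp G$ or disjoint from it \cite[Lemma 3.39]{KM}. Therefore some component $F$ of $\cX_0$ has free strict transform $\widetilde F$. The divisor $G|_{\widetilde F}$ is the pull-back of an effective $\Q$-divisor $G_F$ on $F$, numerically equivalent to $\cD|_F$.

\emph{Step 1: $G_F=\cD|_F$.} In type I, numerical and $\Q$-linear equivalence agree on $F$. No multiple of $\cD|_F$ moves, since its normal bundle is not torsion. This proves the claim.

In type II, $G_F$ is a combination of full fibres of the ruling, of total weight one. So the fibre of $\varphi_1$ over a general point of $\Sigma$ is disjoint from $\Supp G$. It follows that $\widetilde F_L$, $\widetilde F_R$ and all components with image $\Sigma$ are free.

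To each double curve of $\widetilde\cX_0$ that dominates $\Sigma$, attach a divisor on $\Sigma$: restrict $G$ to the curve, push forward, and divide by the degree. On a component with image $\Sigma$, Zariski's lemma shows that $G$ is a combination of full fibres of the Stein factorisation. So all such double curves in that component give the same divisor. The fibres of $\varphi_1$ are connected, and we conclude that $G_{F_L}|_\Sigma=G_{F_R}|_\Sigma$. By \eqref{eq:dihedral}, both $G_{F_L}$ and $G_{F_R}$ are the fibres at infinity. This proves the claim, and we may take $F=F_L$.

\emph{Step 2: a residue.} By Step 1, the divisor $\cD_2-m\widetilde\cX_0=\cD_1-G$ restricts to zero on $\widetilde F$. Since the crossings are normal, it is disjoint from $\widetilde F$. So, if $\sigma$ is a local equation of $\cD$, then near $\widetilde F$ we have $\sigma\circ\varphi_2=t^me$ for a unit $e$.

Near any point of $\cD$ in $\cY$, we can write
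\[
\Omega=a\,\dlog\sigma\wedge\dlog\xi\wedge\dlog t,
\]
with $a$ and $\xi\not\equiv0$ holomorphic. This is clear at smooth points of $\{w=0\}$. At the node, it follows by writing \eqref{eq:W} as $\xi\xi'=\psi(w,t)$, using the Morse lemma with parameters.

Pull this formula back by $\varphi_2$ and take the residue along $\widetilde F$. Locally on $\widetilde F$, we get $\omega_0=a\,\dlog e\wedge\dlog\xi_0$, with $a$ holomorphic, $e$ a unit and $\xi_0$ meromorphic. All double residues of such a form vanish. But the polar divisor of $\omega_0$ on the minimal resolution of $F$ is a cycle, with nonzero double residues at its nodes. Such nodes persist under blowing up. This is a contradiction.
\end{proof}

\subsection{Extension of the time evolution}

\begin{proposition}\label{prop:extend}
After replacing $T$ by a power, $T$ and $T^{-1}$ extend holomorphically to $\cU$. In type I, $T$ is the identity on $U_+$. In type II, its restriction to $t=0$ is given by \eqref{eq:M}, with $k>0$ and $p^\nu=q^k$.
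\end{proposition}

\begin{proof}
Let $\mathcal G\subset\cU\times\cU$ be the closure of the graph of $T$. By Lemma \ref{lem:invariance}, both projections $\mathcal G\to\cU$ are proper.

In type I, a fibre of positive dimension would give a complete curve in $U_+$. So the projections are finite and birational, hence isomorphisms. On $U_+$, the map $T$ preserves $\omega_0$ and changes $h$ by a bounded amount. By \eqref{eq:rho} and Lemma \ref{lem:alg}, it belongs to the finite group $\operatorname{Aut}(S_+,E_+)$. This settles type I. For type II, we proceed in three steps.

\emph{Step 1: the components.} Consider the prime divisors over $\cU$ along which $\Omega$ has a pole. By the local form $x\zeta=t^\nu$, these are $F_L$, $F_R$ and the toric divisors over $\Sigma$. Over $\cU$, the residue of $\Omega$ has one polar curve on each of $F_L$ and $F_R$, and two on each of the others. These curves are smooth and disjoint, so their number does not depend on the birational model. Hence $T$ permutes $F_L$ and $F_R$, and we may assume that it preserves each.

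It follows that a divisor of $\mathcal G$ contracted by one projection is also contracted by the other. It is therefore a product of two curves, which are complete by properness. The complete curves in $\cU\cap\cX_0$ are components of fibres of the two rulings. So $T$ is an isomorphism outside finitely many fibres and points, and it maps general fibres to fibres.

\emph{Step 2: the limit map.} The map induced by $T$ on $\Sigma$ preserves the residue $\pm\dlog s$ of $\omega_0$ and commutes with $s\mapsto1/s$. So it is $s\mapsto\pm s$, and we may assume that it is the identity.

Let the rational function $g(s)$ be the restriction of $(x\circ T)/x$ to $\Sigma$. The restriction of $(\zeta\circ T)/\zeta$ is then $p^\nu/g(s)$. On a general fibre of either ruling, $T$ is a M\"obius transformation fixing the two points of $\Sigma$. Its two multipliers are reciprocal, so
\[
g(s)\,g(q/s)=1,\qquad g(s)\,g(1/s)=p^{2\nu}.
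\]
Thus $g(qs)=p^{-2\nu}g(s)$. This forces $g(s)=\pm p^\nu s^{-k}$ with $q^k=p^{2\nu}$, and so $k>0$. Replacing $T$ by $T^2$ gives \eqref{eq:M}.

The map \eqref{eq:M} is an automorphism of both $F_L\cap\cU$ and $F_R\cap\cU$. On $F_L$, it is the $k$-th iterate of $s_+\mapsto z_L-q/s_+$. On $F_R$, write $s^{-2k}=a+(s-1/s)b$ with $a,b\in\C[z]$. Then $b_2$ divides $a-1$, and the map is
\begin{equation}\label{eq:MR}
(x_1,y_1)\mapsto\Big(ax_1+by_1+\frac{(a-1)a_4}{2b_2},\ \ ay_1+b\,\big(b_2x_1+\tfrac12a_4\big)\Big).
\end{equation}
Squaring once more, we may assume that $M$ preserves every component of every fibre.

\emph{Step 3: regularity.} Call a pair $Z=(Z^L,Z^R)$ of $\Q$-divisors on $F_L\cap\cU$ and $F_R\cap\cU$ \emph{balanced} if both have complete support and $Z^L|_\Sigma=Z^R|_\Sigma$. Put
\[
\langle Z,Z'\rangle=Z^L\cdot Z'^L+Z^R\cdot Z'^R.
\]
As a $1$-cycle on $\cU$, a balanced pair has intersection number zero with $F_L$ and with $F_R$. Intersecting it with closures of divisors therefore defines a linear form on the Picard group of the generic fibre. This form vanishes on the $D_i$, so it is given by a class $\beta_Z\in Q\otimes\Q$.

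Let $A$ be a general very ample divisor on $\cX$, and let $A_\pm$ be its strict pull-backs under $T^{\pm1}$. On each component $F$, we have
\[
A_\pm|_F=(M^{\pm1})^*(A|_F)+Z_\pm^F,
\]
where $Z_\pm^F$ is the fixed part of the restricted linear system. It is effective, has complete support, and contains every curve in $F$ along which $T^{\pm1}$ is undefined. Since $M$ is the identity on $\Sigma$, the pairs $Z_\pm$ are balanced. For $Z=Z_++Z_-$, equation \eqref{eq:alpha} gives
\[
\langle Z,Z\rangle=(A_++A_--2A)\cdot Z=A\cdot(T_*\beta_Z+T_*^{-1}\beta_Z-2\beta_Z)=0.
\]
By Zariski's lemma, $Z^L$ and $Z^R$ are combinations of full fibres. By \eqref{eq:dihedral}, they vanish, and so $Z_\pm=0$.

Hence the projections of $\mathcal G$ contract no divisor. As $\cU$ is $\Q$-factorial, they are isomorphisms.
\end{proof}

\subsection{Growth of areas}
To identify $\alpha$ on $S$, we use the Fubini--Study form $\kappa$ of a very ample divisor $A$ on $\cX$. Since $A\cdot\delta>0$, we can scale $\kappa$ to have integral $1$ over $D_t$. For every $2$-cycle $\beta$ in $U_{t_0}$, equation \eqref{eq:alpha} then gives
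\begin{equation}\label{eq:area}
\int_\beta(T^n)^*\kappa=n\,(\alpha\cdot\beta)+\int_\beta\kappa.
\end{equation}

\section{Solutions of Type I}\label{sec:I}

\begin{proof}[Proof of Theorem \ref{thm:I}]
\emph{Step 1: local solutions.} Near a point of $U_+$, take coordinates $(v,t)$ on $\cU$. By Proposition \ref{prop:extend},
\[
T(v,t)=(v+O(t),\,pt).
\]
Hence $\Lambda=\lim v\circ T^n$ exists uniformly near the point, and $\Lambda(v,0)=v$. In the coordinates $(\Lambda,t)$, the map $T$ is $(\Lambda,t)\mapsto(\Lambda,pt)$.

So each $v\in U_+$ is the limit of exactly one solution, and this solution lies on the holomorphic section $\Lambda=v$. Let $W(v)\in U_{t_0}$ be its initial value. The map $W$ is holomorphic and injective, and $T^n\circ W$ tends to the identity of $U_+$ locally uniformly. In particular, $W^*\omega=\omega_0$.

\emph{Step 2: growth.} Choose the distance on $\cX$ and the metric defining $h$ to be semialgebraic. The function $e^{-h(u)}\dist(u,Tu)$, extended by zero on $\cD$, is continuous and semialgebraic on the compact set $\{|t|\le|t_0|\}\subset\cX$. It vanishes at $t=0$. \L ojasiewicz's inequality \cite[\S2.6]{BCR} gives
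\begin{equation}\label{eq:loj}
\dist(u,Tu)\le C\,|t|^c\,e^{h(u)}.
\end{equation}

Let $u_n\to v$ and $H=h(v)$. We claim that $h(u_n)\le H+1$ for all $n\ge C_1(H+1)$, with $C_1$ independent of $v$. This holds for large $n$, and we use descending induction. If it holds for all indices greater than $n$, then $h(u_j)\le H+C$ for $j\ge n$, by Lemma \ref{lem:invariance}. Summing \eqref{eq:loj} gives
\[
\dist(u_n,v)\le Ce^H|p|^{cn}.
\]
Since $e^{-h}$ is Lipschitz, this yields $e^{-h(u_n)}\ge\frac12e^{-H}$ once $C_1$ is large. The claim follows.

Applying Lemma \ref{lem:invariance} to the remaining $O(H+1)$ steps, we find
\[
h(W(v))\le C\,(h(v)+1).
\]
By \eqref{eq:rho}, Lemma \ref{lem:alg} applies to $W$. So $W^{-1}$ extends to the contraction $\pi_+:S\to S_+$ of disjoint lines $L_1,\dots,L_l$. This proves (i) and (ii) for these lines.

The same estimate, with ascending induction, shows that a solution converges in $U_+$ as soon as $h(u_n)\le cn$ for one sufficiently large $n$. This gives the lower bound in (iii). The upper bound follows from Lemma \ref{lem:invariance}.

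\emph{Step 3: the translation vector.} Choose a small holomorphic disc $\Delta_i\subset U_{t_0}$ meeting $L_i$ transversally at its centre. Any cycle $\beta$ in $U_{t_0}$ is homologous to $\sum(\beta\cdot L_i)\Delta_i$ plus a chain in $W(U_+)$. On this chain, the integrals of $(T^n)^*\kappa$ are bounded. So \eqref{eq:area} gives
\[
\sum_i(\beta\cdot L_i)\int_{\Delta_i}(T^n)^*\kappa=n\,(\alpha\cdot\beta)+O(1).
\]
The $L_i$ are linearly independent modulo $K_S$. It follows that
\[
\int_{\Delta_i}(T^n)^*\kappa=m_in+O(1),\qquad \alpha\equiv\sum m_iL_i,
\]
for rational numbers $m_i$. As the integrals are areas, $m_i\ge0$.

Suppose that $m_i=0$, and let $\tau$ be a coordinate on $\Delta_i$ vanishing at its centre. By Fatou's lemma, the limit map $\Delta_i\setminus\{0\}\to U_+\subset\cX_0$ has finite area. It therefore extends holomorphically to $\Delta_i$. So along this map, $h$ is either bounded or comparable to $\log(1/|\tau|)$. But the limit map is $\pi_+$, which sends the centre to $E_+$. By \eqref{eq:rho}, $h$ is comparable to $\sqrt{\log(1/|\tau|)}$. This contradiction shows that $m_i>0$, and proves \eqref{eq:zariski}.
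\end{proof}

\section{Solutions of Type II and the Connection Problem}\label{sec:II}

By \eqref{eq:r} and \eqref{eq:omega}, the form $\pm\omega_0$ equals $\dlog s\wedge\dlog r_L$ on $F_L$ and $\dlog s\wedge\dlog r_R$ on $F_R$. It thus defines a $2$-form $\omega_0$ on $\overline V_t$, without zeros and with polar divisor $E_+$. Since $g(s)=p^\nu s^{-2k}$, the map $M$ respects \eqref{eq:glue}. It gives isomorphisms $\overline V_t\to\overline V_{pt}$ which fix $E_+$ pointwise.

In this section, we let the initial time $t$ vary in a small punctured disc, and write $t_n=p^nt$.

\subsection{Solutions with prescribed data}\label{subsec:wave}
We first specify the trivialisations $\iota_t$. Near $F_L^\circ$, the rational map $(z:\eta:w)$ sends $P$ to a point independent of $t$. It therefore lifts to a retraction onto $F_L^\circ$, and we let $\iota_t$ be its local inverse on $U_t$.

For $F_R^\circ$, the Nullstellensatz gives a polynomial vector field $\mathbf n$ on $\C^3$ which is everywhere transverse to this smooth hypersurface. We set $\iota_t(v)=v+\tau\,\mathbf n(v)$, where $\tau$ is the small solution of \eqref{eq:right}.

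In both cases, $\iota$ is a holomorphic semialgebraic embedding of a semialgebraic neighbourhood of $F^\circ\times\{0\}$.

\begin{lemma}\label{lem:wave}
Every $v\in V_t$ is the asymptotic datum of exactly one solution, and this solution satisfies Theorem {\rm\ref{thm:II}(iii)}. Its initial value $W_t(v)\in U_t$ is holomorphic in $(v,t)$. The maps $W_t$ are injective, and
\[
W_t^*\omega=\omega_0,\qquad T\circ W_t=W_{pt}\circ M.
\]
\end{lemma}

\begin{proof}
\emph{Over the annulus.} Near a point of $\cA\subset\Sigma$, write $s$ for the coordinate $s_+$, and put $e=|x|+|\zeta|+|t|$. By Proposition \ref{prop:extend},
\[
T(s,x,\zeta,t)=\big(s+O(e),\ g(s)x\,(1+O(e)),\ s^{2k}\zeta\,(1+O(e)),\ pt\big).
\]
Let $T_0$ be the same map without the error terms. On $\cA$, we have $|g(s)|<1$ and $|s^{2k}|<1$, so $e$ decreases geometrically along orbits. Hence $T_0^{-n}T^n$ converges uniformly near the point, to a map of the form
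\[
(s+O(e),\ ax,\ \zeta/a,\ t),\qquad a=1+O(e).
\]
This is a local automorphism of $\{x\zeta=t^\nu\}$ which conjugates $T$ to $T_0$. Apply its inverse to the orbit
\[
\big(s,\ rg(s)^n,\ t_n^\nu r^{-1}g(s)^{-n},\ t_n\big)
\]
of $T_0$. This gives the unique solution with datum $(s,r)$, together with its convergent expansion. Letting $n\to\infty$ in $(T^n\circ W_t)^*\omega$ shows that $W_t^*\omega=\omega_0$.

\emph{Over the segments.} Let $F$ be $F_L$ or $F_R$, and $I$ the corresponding segment. Embed $F^\circ$ as a closed subvariety of $\C\times\C^3$, with the base coordinate first. For $F_R^\circ$, the other coordinates are $(x_1,y_1,1)$. For $F_L^\circ$, they are
\[
s_+^j/(s_+^2-z_Ls_++q),\qquad j=0,1,2.
\]
By \eqref{eq:MR} and the formula preceding it, $M^{\pm1}$ acts linearly on $\C^3$, by a matrix polynomial in the base coordinate. Its eigenvalues are $1,s^{\pm2k}$ or $1,g(s)^{\pm1}$, and these have modulus one over $I$. So, for any $\epsilon>0$, the matrices of $M^{\pm n}$ and their derivatives are $O(e^{\epsilon n})$ over some neighbourhood of $I$.

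The semialgebraic map $\iota_{pt}^{-1}T\iota_t(v)-Mv$ is holomorphic and vanishes at $t=0$. It has norm less than one on a semialgebraic neighbourhood of $F^\circ\times\{0\}$. Such a neighbourhood contains a set $\{|t|\le c\,(1+\|v\|)^{-C}\}$, by \cite[\S2.6]{BCR}. On this set, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
\|\iota_{pt}^{-1}T\iota_t(v)-Mv\|\le C\,|t|\,(1+\|v\|)^C.
\end{equation}
Choose $\epsilon$ small. On a small coordinate ball about any point of $F^\circ$ over $I$, we obtain
\[
\Phi_n:=M^{-n-1}\,\iota_{t_{n+1}}^{-1}\,T\,\iota_{t_n}\,M^n=\mathrm{id}+O(|p|^{n/2}).
\]
For large $N$, the compositions $\Phi_n\circ\dots\circ\Phi_N$ therefore converge on a smaller ball, to a holomorphic map close to the identity. Inverting it, we find for each $v$ near the centre a unique solution of the form
\begin{equation}\label{eq:shadow}
u_n=\iota_{t_n}M^n(v_n),\qquad v_n\to v.
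\end{equation}
It depends holomorphically on $(v,t)$, and $v_n-v=O(|p|^{n/2})$.

\emph{Gluing.} We may take the balls to avoid the singular fibres over $\cA$. Let $v$ be a point of such a ball lying over $s\in\cA$. Then $M^nv_n$ tends to $s\in\Sigma$. As $v_n\to v$ geometrically, the normalisation of \eqref{eq:r} gives
\[
x(M^nv_n)/g(s)^n\to r_L(v)\qquad\text{or}\qquad s^{2kn}x_1(M^nv_n)\to r_R(v),
\]
on $F_L$ and $F_R$ respectively. By the argument for \eqref{eq:schwarz}, $\iota_{t_n}$ changes these coordinates by $O(|p|^{n/2})$, which does not affect the limits. Since $x=t_n^\nu x_1$, the solution \eqref{eq:shadow} has datum $(s,r)$, with $r$ given by \eqref{eq:glue}. So the local constructions agree and define $W_t$ on all of $V_t$.

A solution with datum over $\cA$, $I_L$ or $I_R$ accumulates only on $\cA\subset\Sigma$, on the part of $F_L$ over $I_L$, or on the part of $F_R$ over $I_R$, respectively. These three sets are disjoint. Hence a solution has at most one datum, and $W_t$ is injective. The identity $T\circ W_t=W_{pt}\circ M$ follows from uniqueness.
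\end{proof}

\subsection{Growth}
Here the growth estimate comes from compactness of the curve $B=\C^*/p^\Z$ of initial times.

\begin{lemma}\label{lem:growth}
The map $W_{t_0}$ satisfies the growth condition of Lemma \ref{lem:alg}.
\end{lemma}

\begin{proof}
\emph{The target.} Let $\mathcal H_t=H^0(S_t,\mathcal O(3E_t))$, regarded as a space of functions on $U_t$. The higher cohomology vanishes, as $E_t=-K_{S_t}$ is nef and big. By Proposition \ref{prop:S}(iii), these spaces form a holomorphic vector bundle over the punctured disc.

By \eqref{eq:rho}, $\mathcal H_t$ is characterised by a growth condition in terms of $h$, which $T$ preserves. So the bundle descends to $B$. Give it a Hermitian metric and put
\[
\widetilde\rho(u)=\log\|\mathrm{ev}_u\|,
\]
where $\mathrm{ev}_u\in\mathcal H_t^*$ is evaluation at $u\in U_t$. This function is smooth and $T$-invariant, and it equals $3\rho+O(1)$ on each $U_t$. Since $\mathrm{ev}$ is a nowhere vanishing holomorphic section of a bundle pulled back from $B$, we have
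\begin{equation}\label{eq:levi}
i\partial\bar\partial\widetilde\rho\ge-C\,i\,\dlog t\wedge\dlog\bar t.
\end{equation}

\emph{The source.} The quotient of $\bigcup_t\overline V_t$ by $M$ is a compact complex threefold over $B$. The curves $E_+$ sweep out a divisor $\mathcal E=E_+\times B$ in it. By Lemma \ref{lem:wave}, $\widetilde\rho\circ W$ is a well-defined function on the complement of $\mathcal E$.

Over $\cA\times B$, the normal bundle $N$ of $\mathcal E$ is given by the identification
\[
(s,t,r)\sim(s,\,pt,\,g(s)r).
\]
So $N$ has degree zero on $\{s\}\times B$. On the other hand, $c_1(N)$ takes the value $\pm2k\ne0$ on the product of a circle $|s|=\mathrm{const}$ with a loop in $B$ running from $t$ to $pt$.

Represent $c_1(N)$ by a translation-invariant Hermitian form on the torus $\mathcal E$. We have just shown that the direction of $B$ is isotropic for this form, but is not in its kernel. The form is therefore indefinite.

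Choose a metric on $\mathcal O(\mathcal E)$ with this curvature along $\mathcal E$. Let $\rho'$ be minus the logarithm of the norm of a defining section. Near $\mathcal E$, the hyperplanes $\ker\partial\rho'$ are close to the tangent spaces of $\mathcal E$. So there is an $R_0$ such that, at every point with $\rho'\ge R_0$, the Levi form of $\rho'$ is at most $-c$ on some unit vector in $\ker\partial\rho'$.

\emph{A maximum principle.} On $\{R_0\le\rho'<R\}$, consider
\[
\widetilde\rho\circ W-C_1\rho'-\frac1{R-\rho'}.
\]
This function attains its maximum. By \eqref{eq:levi}, its Levi form on the above vector is at least $C_1c-C$. This is positive for a large $C_1$ independent of $R$. So the maximum is attained on $\{\rho'=R_0\}$. Letting $R\to\infty$, we obtain $\widetilde\rho\circ W\le C_1\rho'+C$.
\end{proof}

\subsection{The conic bundle}
\begin{proof}[Proof of Theorem \ref{thm:II}]
By Lemmas \ref{lem:alg}, \ref{lem:wave} and \ref{lem:growth}, $W_{t_0}^{-1}$ extends to a contraction $\pi_+:S\to S_+$ of disjoint lines. There are at most $8-d$ of them, since $S_+$ is a conic bundle. This proves (i) and (iii).

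Let $f$ be the fibre class of $S\to\PP^1$. Choose one component $L_i$ in each singular fibre. Together with $K_S$ and $f$, these form a basis of $\Pic(S)\otimes\Q$. Replacing $L_i$ by $f-L_i$ where necessary, we can write
\[
\alpha\equiv m_0f+\sum m_iL_i,\qquad m_i\ge0\quad(i\ge1).
\]
To prove \eqref{eq:zariski} and (ii), it remains to show that $m_0>0$.

Fix a small disc $\Delta\subset\cA$ over which $S$ has no singular fibre. Its preimage in $E$ consists of two discs. The class $H=E+\sum L_i$ is the pull-back of the anticanonical class of the del Pezzo surface of degree $8$ obtained by contracting the $L_i$. We have
\[
H\cdot E=8,\qquad H\cdot f=2,\qquad H\cdot L_i=0.
\]
For large $j$, the sums of $4j$ points of an open disc cover $E$. By Abel's theorem, $|jH|_E|$ then contains a reduced divisor with $4j$ points in each of our two discs. By Kodaira vanishing on the surface of degree $8$, this divisor is cut out by an effective divisor $\Gamma\in|jH|$.

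The class $\beta=\Gamma-4jf$ lies in $K_S^\perp$, and $\alpha\cdot\beta=2jm_0$. We represent it by a cycle in $U_{t_0}$ as follows. Take the $4j$ fibres over points of $\Delta$. Remove small discs about the points of $E$, both from these fibres and from $\Gamma$, and join the resulting boundaries by tubes over $\Delta$. The cycle is then a compact part $\Gamma'$ of $\Gamma$, plus a chain over $\Delta$. On this chain $T^n$ converges uniformly, with its derivatives. So \eqref{eq:area} gives
\begin{equation}\label{eq:m0}
\int_{\Gamma'}(T^n)^*\kappa=2jm_0\,n+O(1).
\end{equation}

Since $\Gamma\cdot f>0$, the set $\Gamma'$ contains a small disc which is a graph over a neighbourhood of a general point of $I_L$. On this disc, $T^n$ is given by \eqref{eq:shadow}, and
\[
\frac1n\log r_L(M^nv_n)\to\log g(s)
\]
uniformly. The limit is nonconstant, and is purely imaginary at the centre. By Rouch\'e's theorem, $r_L(M^nv_n)$ takes every value in $\{1\le|r_L|\le2\}$ at least $cn$ times.

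The corresponding points $u_n$ stay near a fixed compact subset of $F_L^\circ$. There, $\kappa$ dominates a positive multiple of $i\,\mathrm dr_L\wedge\mathrm d\bar r_L$, where $r_L$ is extended by means of $\iota$. So the left-hand side of \eqref{eq:m0} is at least $cn$, and $m_0>0$.
\end{proof}

\subsection{The connection map}
\begin{proof}[Proof of Theorem \ref{thm:conn}]
By Lemma \ref{lem:normal}, one of Theorems \ref{thm:I} and \ref{thm:II} applies at each critical point. Since \eqref{eq:zariski} is unique, the type is I if $m_0=0$ and II if $m_0>0$.

A solution outside the lines contracted by $\pi_+$ and $\pi_-$ has data $\pi_+(u_0)$ and $\pi_-(u_0)$. The surfaces $S_\pm$ are del Pezzo, being blow-downs of $S$. By construction and Lemma \ref{lem:alg}, both morphisms preserve the $2$-forms and are isomorphisms on $E$.

The surface $S$ is either $\PP^1\times\PP^1$ or a blow-up of $\PP^2$ at points of $E$. Given a marking of $\Pic(S)$, the restriction map $K_S^\perp\to\Pic^0(E)$ determines the embedding of $E$ and these points, up to a translation of $E$. By Proposition \ref{prop:S}(ii), $\chi_{t_0}\bmod q^\Z$ therefore determines $(S,E)$ up to finitely many choices. Finally, $S$ has finitely many lines, and the groups $\operatorname{Aut}(S_\pm,E_\pm)$ are finite by Lemma \ref{lem:alg}. So there are only finitely many possibilities for $\pi_\pm$.
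\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that a $q$-Painlev\'e equation with $0<|q|<1$ and non-splitting parameters has one of two general behaviours at each critical point. Which one occurs is read off from the Zariski decomposition of the translation vector. Passing from a solution to its asymptotic data contracts disjoint lines on a del Pezzo surface, and the connection map is the birational transformation between two such contractions.

Several questions are not settled here. We have not derived expansions for the solutions on the contracted lines, beyond the rate of escape in Theorem \ref{thm:I}(iii). We expect the quicksilver solutions of \cite{Joshi,Holroyd} to be among them. For a given equation, one would also like to fix the finitely many choices in Theorem \ref{thm:conn} and write the connection map in theta functions, as \cite{Rof} does for $q\Psix$. Parameters violating \eqref{eq:ns}, and the case $|q|=1$, lie outside our assumptions.

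\begin{thebibliography}{99}
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{CMR} L. Chekhov, M. Mazzocco and V. Rubtsov, \emph{Quantised Painlev\'e monodromy manifolds, Sklyanin and Calabi--Yau algebras}, arXiv:1905.02772.
\bibitem{CDW} A. Clingher, R. Donagi and M. Wijnholt, \emph{The Sen limit}, arXiv:1212.4505.
\bibitem{Demailly} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, Institut Fourier, 2012.
\bibitem{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, \emph{Asymptotically Calabi metrics and weak Fano manifolds}, arXiv:2111.09287.
\bibitem{Holroyd} J. Holroyd, \emph{Quicksilver asymptotics and pole arrays for $q$-Painlev\'e II}, arXiv:2610.27525.
\bibitem{Jimbo} M. Jimbo, \emph{Monodromy problem and the boundary condition for some Painlev\'e equations}, Publ. Res. Inst. Math. Sci. 18 (1982), 1137--1161.
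\bibitem{JNS} M. Jimbo, H. Nagoya and H. Sakai, \emph{CFT approach to the $q$-Painlev\'e VI equation}, J. Integrable Syst. 2 (2017), xyx009.
\bibitem{Joshi} N. Joshi, \emph{Quicksilver solutions of a $q$-difference first Painlev\'e equation}, arXiv:1306.5045.
\bibitem{JRA1} N. Joshi and P. Roffelsen, \emph{Analytic solutions of $q$-$P(A_1)$ near its critical points}, arXiv:1510.07433.
\bibitem{JR} N. Joshi and P. Roffelsen, \emph{On the monodromy manifold of $q$-Painlev\'e VI and its Riemann--Hilbert problem}, arXiv:2202.10597.
\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.
\bibitem{Looijenga} E. Looijenga, \emph{Rational surfaces with an anti-canonical cycle}, Ann. of Math. 114 (1981), 267--322.
\bibitem{Mano} T. Mano, \emph{Asymptotic behaviour around a boundary point of the $q$-Painlev\'e VI equation and its connection problem}, Nonlinearity 23 (2010), 1585--1608.
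\bibitem{MN} Y. Matsuhira and H. Nagoya, \emph{Combinatorial expressions for the tau functions of $q$-Painlev\'e V and III equations}, arXiv:1811.03285.
\bibitem{ORS} Y. Ohyama, J.-P. Ramis and J. Sauloy, \emph{The space of monodromy data for the Jimbo--Sakai family of $q$-difference equations}, Ann. Fac. Sci. Toulouse Math. 29 (2020), 1119--1250.
\bibitem{RS} J.-P. Ramis and J. Sauloy, \emph{Geometry of the space of monodromy data}, arXiv:2301.04083.
\bibitem{Rof} P. Roffelsen, \emph{On $q$-Painlev\'e VI and the geometry of Segre surfaces}, arXiv:2305.17912.
\bibitem{RoSt} P. Roffelsen and A. Stokes, \emph{On monodromy of monodromy surfaces}, arXiv:2608.25594.
\bibitem{Sakai} H. Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. 220 (2001), 165--229.
\end{thebibliography}

\end{document}
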